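\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\renewcommand{\Re}{{\rm Re}\,}
\renewcommand{\Im}{{\rm Im}\,}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Laplace series and trigonometric integrals]
{Non-uniqueness for Laplace series on the two-sphere and for multiple trigonometric integrals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve the Cantor uniqueness problem for the two-dimensional sphere by constructing a non-trivial series of spherical harmonics which converges absolutely to zero at every point. We also show that uniqueness fails for circularly convergent trigonometric integrals in the plane. Both results extend to all higher dimensions.
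\end{abstract}

\maketitle

\section{Introduction}

By Cantor's theorem, a trigonometric series converging to zero at every point of the circle has zero coefficients. The circle is both a torus and a sphere, so this theorem suggests two questions in higher dimensions. We show that they have opposite answers.

Let us first recall what is known in the two cases. Denote by $\cH_n(S^d)$ the space of spherical harmonics of degree $n$ on the unit sphere $S^d\subset\R^{d+1}$, and set $\cH_n=\cH_n(S^2)$.

\begin{theorem}\label{torus}
{\rm (V.~L.~Shapiro \cite{Sh57} and R.~Cooke \cite{Co} for $d=2$, J.~Bourgain \cite{Bo} for all $d$)} If
$$
\lim_{R\to\infty}\sum_{k\in\mathbb Z^d,\,|k|<R}c_ke^{ik\cdot x}=0,\qquad x\in\R^d,
$$
then all $c_k$ vanish.
\end{theorem}

\begin{theorem}\label{rudin}
{\rm (W.~Rudin, \cite{Ru50})} Let $Y_n\in\cH_n$, and suppose that $\sum_{n\ge1}Y_n/(n(n+1))$ is the Laplace series of a continuous function. If
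\begin{equation}\label{null}
\sum_{n\ge0}Y_n(x)=0
\end{equation}
for every $x\in S^2$, then all $Y_n$ vanish.
\end{theorem}

For related results see \cite{AW,Me,Ru55}. Theorem~\ref{torus} needs no a priori assumption because on the torus convergence restricts the size of the coefficients \cite{Co,Con}. It is a long-standing problem whether \eqref{null} alone implies uniqueness on $S^2$, see \cite[Chapter 3]{Sh11}.

The answer is negative, even for absolutely convergent series of subexponential growth. We call a non-decreasing function $\omega:[0,\infty)\to[0,\infty)$ a \emph{weight} if
\begin{equation}\label{weight}
\lim_{t\to\infty}\frac{\omega(t)}{\log t}=\infty,\qquad
\int_1^\infty\frac{\omega(t)}{t^2}\,dt=\infty .
\end{equation}
An example is $\omega(t)=t/\log(e+t)$.

\begin{theorem}\label{main}
Let $\omega$ be a weight. There exist real $Y_n\in\cH_n$, not all zero, such that

{\rm (a)} $\|Y_n\|_\infty\le e^{\omega(n)}$ for all $n$;

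{\rm (b)} $\sum_n n^s|Y_n(x)|<\infty$ for all $x\in S^2$ and $s>0$;

{\rm (c)} $\sum_nY_n(x)=0$ for all $x\in S^2$.
\end{theorem}

The pointwise decay in (b) cannot be improved to a quasianalytic one.

\begin{proposition}\label{decay}
Let $\omega$ be a weight and $Y_n\in\cH_n$. If $Y_n(x)=O(e^{-\omega(n)})$ and \eqref{null} holds for each $x$ in a non-empty open subset of $S^2$, then all $Y_n$ vanish.
\end{proposition}

Our second subject is the uniqueness problem for trigonometric integrals. Let $F\in L^1_{\rm loc}(\R^d)$, and suppose that
\begin{equation}\label{nullint}
\lim_{R\to\infty}\int_{|\xi|<R}F(\xi)e^{ix\cdot\xi}\,d\xi=0,\qquad x\in\R^d.
\end{equation}
For $d=1$ it follows that $F=0$, by a theorem of Offord \cite{Of}. For $d\ge2$, uniqueness theorems were obtained by Shapiro \cite{Sh54,Sh55} under additional restrictions on $F$; see also \cite{He}. In contrast with Theorem~\ref{torus}, some such restriction is necessary.

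\begin{theorem}\label{plane}
Let $d=2$, and let $\omega$ be a weight. There exists a non-zero $F\in C^\infty(\R^d)$ satisfying \eqref{nullint} such that $|F(\xi)|\le e^{\omega(|\xi|)}$ and
$$
\int_0^\infty\lambda^s\Bigl|\int_{|\xi|=\lambda}F(\xi)e^{ix\cdot\xi}\,dS(\xi)\Bigr|\,d\lambda<\infty,
\qquad x\in\R^d,\ s>0.
$$
\end{theorem}

Property (b) allows us to transfer the series of Theorem~\ref{main} to all remaining dimensions.

\begin{theorem}\label{high}
For every $d\ge3$, Theorem~\ref{main} holds on $S^d$, and Theorem~\ref{plane} holds on $\R^d$.
\end{theorem}

The growth condition \eqref{weight} and the Baire argument of Section 3 are in the spirit of the work of Borichev and Tomilov \cite{BT} on boundary uniqueness for harmonic functions, where growth is balanced against the width of the approach domain. There, smallness on a line spreads to a cusp whose width is dictated by the growth \cite[Lemma 5.1]{BT}. Non-uniqueness is produced in two ways \cite[Section 3]{BT}: by a singular function which is odd across a radius, and by cutting off a rapidly growing function and correcting the error. Our construction has similar features. A given function is approximated in a lune by very large harmonics which are odd across both sides of the lune, and these harmonics are cut off just outside the lune. The errors are corrected in the same way in narrower lunes. From the second correction on, we work so close to the sides of the earlier lunes that the original harmonics are small there.

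Making approximations fail on sets which eventually leave every point is a device going back to Runge. For null series on the circle along subsequences of partial sums, see Kozma and Olevski\u\i\ \cite{KO} and the references there. Our other tools are Whittaker's integral for harmonic functions \cite[\S18.3]{WW}, the complex source beams of Deschamps \cite{De}, and a theorem of Levinson.

Section 2 contains the proof of Theorem~\ref{main}, and Section 3 that of Proposition~\ref{decay}. Theorem~\ref{plane} is obtained in Section 4, and Theorem~\ref{high} in Section 5.

\section{The proof of Theorem~\ref{main}}\label{sphere}

If $\omega$ is a weight and $\kappa>0$, then $\kappa\omega$ and $\sigma(t)=\min(\omega(t),\kappa t)$ are weights. Indeed, either $\sigma=\omega$ near infinity, or $\sigma(t_0)=\kappa t_0$ for arbitrarily large $t_0$, and then $\int_{t_0}^\infty\sigma(t)t^{-2}dt\ge\kappa$ for these $t_0$. We use the following result.

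\begin{theorem}\label{lev}
{\rm (N.~Levinson \cite{Le}, see \cite[Section VII A]{Ko})} Let $\nu$ be a finite complex measure on $\R$ such that $|\nu|([t,\infty))=O(e^{-\sigma(t)})$, $t\to\infty$, for a weight $\sigma$. If the Fourier transform of $\nu$ vanishes on an interval, then $\nu=0$.
\end{theorem}

Let $\Pi_n$ be the orthogonal projection onto $\cH_n$. Let $R_1,R_2,R_3$ be the infinitesimal rotations about the coordinate axes, and set
$$
|f|_s(x)=\max\{|R_{i_1}\cdots R_{i_l}f(x)|:\ 0\le l\le s\}.
$$
We write the points of $S^2$ as $x=(x_1,r\cos\varphi,r\sin\varphi)$, $r\ge0$. For real $t$ put
$$
\zeta_t(x)=x_1+i(x_2\cos t+x_3\sin t)=x_1+ir\cos(t-\varphi).
$$
Then $\zeta_t^n\in\cH_n$ and
\begin{equation}\label{beam}
|\zeta_t(x)|^2=1-r^2\sin^2(t-\varphi).
\end{equation}
For even $m\ge2$ and $n\ge m$, the classical integral for the associated Legendre functions (see \cite[Chapters XV, XVIII]{WW}) reads
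\begin{gather}
\int_0^{2\pi}\zeta_t(x)^n\sin mt\,dt=w_{n,m}(x_1)\sin m\varphi,\label{whit}\\
w_{n,m}(\tau)=\pm\frac{2\pi\, n!}{(n+m)!}(1-\tau^2)^{m/2}P_n^{(m)}(\tau),\notag
\end{gather}
where $P_n$ is the Legendre polynomial. For fixed $m$, the $w_{n,m}$ are real polynomials of degree $n$, bounded by $2\pi$ on $[-1,1]$ and orthogonal in $L^2(-1,1)$, with
$$
\|w_{n,m}\|_2^2=\frac{8\pi^2}{2n+1}\cdot\frac{n!^2}{(n+m)!\,(n-m)!}\ge\frac{c(m)}n,\qquad c(m)>0.
$$

\begin{lemma}\label{dense}
Let $\sigma$ be a weight, $m\ge2$ even, $0<a<1$, $s\in\mathbb N$, $\eps>0$. The set $V$ of finite sums $\sum_{n>s+m}c_nw_{n,m}$ with $\sum|c_n|e^{-\sigma(n)}<\eps$ is dense in $C^s[-a,a]$.
\end{lemma}

\begin{proof}
Write $w_n=w_{n,m}$. The set $V$ is convex and balanced. By the Hahn--Banach theorem, it suffices to show that a continuous functional $\mu$ bounded on $V$ is zero. For such $\mu$ we have $\mu(w_n)=O(e^{-\sigma(n)})$, so the series
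$$
G=\sum_{n\ge m}\mu(w_n)\|w_n\|_2^{-2}w_n
$$
converges uniformly on $[-1,1]$. The equality
\begin{equation}\label{repr}
\int_{-1}^1G\phi\,d\tau=\mu(\phi|_{[-a,a]})
\end{equation}
holds for $\phi=w_n$, and thus for all polynomial multiples of $(1-\tau^2)^{m/2}$. By approximation, it holds for all $\phi\in C^s[-1,1]$ vanishing near $\pm1$. In particular, $G=0$ on $(a,1)$. The Fourier coefficients $\gamma_k$ of $G(\cos\theta)$ satisfy
$$
\sum_{k\ge t}|\gamma_k|\le C\sum_{n\ge t}n^2e^{-\sigma(n)}=O(e^{-\sigma(t)/2}),\qquad t\to\infty.
$$
Theorem~\ref{lev} gives $G=0$, and \eqref{repr} gives $\mu=0$.
\end{proof}

From now on, \emph{arcs} are closed arcs of $\T=\R/\pi\mathbb Z$. Thus a condition $\varphi\in J$ describes a pair of opposite lunes. We denote by $cJ$ the arc concentric with $J$ of length $c|J|$. The numbers $\pi/q$ with even $q\ge4$ are called \emph{admissible}. Given $J$ and $0<\eta\le|J|/4$, let $J^-$ and $J^+$ be the two arcs of length $\eta$ adjacent to $J$ from the outside.

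The next lemma is the main step. It is essential that the estimate (iii) holds at the endpoints of $J$.

\begin{lemma}\label{lune}
Let $J$ be an arc of admissible length, and $0<\eta\le|J|/4$. Let $g$ be smooth for $r>0$, $\pi$-periodic in $\varphi$, and equal to zero for $\varphi\notin\frac12J$. For any $\rho,\eps\in(0,1)$ and $s\in\mathbb N$ there is a finite sum $h$ of spherical harmonics of degrees greater than $s$ such that

{\rm (i)} $\|\Pi_nh\|_\infty\le\eps e^{\omega(n)}$ for all $n$;

{\rm (ii)} $|g-h|_s(x)\le\eps$ if $r\ge\rho$ and $\varphi\notin\frac14J^-\cup\frac14J^+$;

{\rm (iii)} $\sum_nn^s|\Pi_nh(x)|\le\eps$ if $r\ge\rho$ and $\varphi$ is not an interior point of any of the three arcs $J^-$, $J$, $J^+$.
\end{lemma}

\begin{proof}
After a rotation, $J=[0,\pi/q]$. Define $\kappa>0$ and a weight $\sigma$ by
$$
e^{-4\kappa}=1-\rho^2\sin^2(\eta/8),\qquad \sigma(t)=\min(\omega(t),\kappa t).
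$$
Let $\tilde g$ be equal to $g$ for $0\le\varphi\le\pi/q$, and odd and $2\pi/q$-periodic in $\varphi$. It is smooth for $r>0$, and it is $\pi$-periodic because $q$ is even. If $\chi$ is the indicator function of $[-\eta/2,\pi/q+\eta/2]+\pi\mathbb Z$, then
\begin{equation}\label{chig}
\chi(\varphi)\tilde g=g.
\end{equation}

The Fourier series of $\tilde g$ in $\varphi$ has the form $\sum_{m\in q\mathbb N}u_m(x_1)\sin m\varphi$. It converges with all derivatives uniformly for $r\ge\rho$. Fix a partial sum whose error, measured by $|\cdot|_s$, is at most $\eps/4$ there. Let $\eps'>0$; the constants $C$ below do not depend on $\eps'$. Apply Lemma~\ref{dense}, with $a=\sqrt{1-\rho^2}$, to each $u_m$ in the partial sum. By \eqref{whit}, we obtain finitely many linear combinations $b_n$, $n>s$, of the functions $\sin mt$, $m\in q\mathbb N$, such that
$$
\sum_n\|b_n\|_\infty e^{-\sigma(n)}\le\eps',
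$$
and the harmonics $\tilde h_n=\int_0^{2\pi}\zeta_t^n\,b_n(t)\,dt$ satisfy
\begin{equation}\label{appr}
\Bigl|\tilde g-\sum_n\tilde h_n\Bigr|_s(x)\le\frac\eps2,\qquad r\ge\rho.
\end{equation}
By \eqref{whit}, every $\tilde h_n$ vanishes when $\varphi$ is an endpoint of $J$.

We now cut off under the integral sign, which preserves harmonicity:
$$
h_n=\int_0^{2\pi}\zeta_t^n\,b_n(t)\chi(t)\,dt\in\cH_n,\qquad h=\sum_nh_n .
$$
Then $\|h_n\|_\infty\le2\pi\eps'e^{\omega(n)}$. Let $x$ be as in (ii). The jumps of $\chi$ are at the centers of $J^\pm$. Hence $\chi(\varphi)$ is constant near $x$, and in the integral
$$
h_n-\chi(\varphi)\tilde h_n=\int_0^{2\pi}\zeta_t^n\,b_n(t)\bigl(\chi(t)-\chi(\varphi)\bigr)\,dt
$$
only those $t$ contribute for which $|\sin(t-\varphi)|\ge\sin(\eta/8)$. For these $t$, \eqref{beam} gives $|\zeta_t(x)|\le e^{-2\kappa}$, and therefore $|\zeta_t^n|_s(x)\le Cn^se^{-2\kappa n}$. It follows that
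\begin{equation}\label{cut}
\sum_nn^s|h_n-\chi(\varphi)\tilde h_n|_s(x)\le C\sum_nn^{2s}e^{-2\kappa n}\|b_n\|_\infty\le C\eps'.
\end{equation}
For small $\eps'$ we obtain (i), and (ii) follows from \eqref{chig}--\eqref{cut}. If $x$ is as in (iii), then \eqref{cut} applies, and either $\chi(\varphi)=0$ or all $\tilde h_n(x)$ vanish. This proves (iii).
\end{proof}

The error $g-h$ may be large over $\frac14J^\pm$ and near the poles. We remove the first part using the arcs $J^\pm$, and the second using a lune with another pair of poles.

\medskip
{\bf The arcs.} We shall choose admissible numbers $\delta_k$, $k\ge3$, starting with $\delta_3=\pi/4$. Put $I_k=[-\delta_k/2,\delta_k/2]$, and define families $\cJ_k$ of arcs of length $\delta_k$ by
$$
\cJ_3=\{I_3\},\qquad \cJ_{k+1}=\{I_{k+1}\}\cup\{J^-,J^+:J\in\cJ_k\},
$$
where $J^\pm$ are formed with $\eta=\delta_{k+1}$. These families are invariant under $t\mapsto-t$. Let $E_k$ consist of $0$ and the endpoints of the arcs in $\cJ_k$. We always require that
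\begin{equation}\label{sep}
10\,\delta_{k+1}\le\min\{\dist(t,t'):t,t'\in E_k,\ t\ne t'\}.
\end{equation}
Then $\delta_{k+1}\le\delta_k/20$ and, by induction, the arcs $J^-\cup J\cup J^+$, $J\in\cJ_k$, are pairwise disjoint. Set
\begin{gather*}
A_k=\bigcup_{J\in\cJ_k}J,\qquad D_k=\bigcup_{J\in\cJ_k}\tfrac12J,\\
B_k=\{t\in A_k\cup A_{k+1}:\dist(t,E_{k+1})>2\delta_{k+2}\}.
\end{gather*}
Every point of $A_{k+1}$, in particular every point of $E_{k+1}$, is within $\delta_{k+1}$ of $E_k$. Hence
$$
\dist(t,E_k)\le2\delta_{k+1},\qquad t\in A_l,\ l>k.
$$
Consequently, $B_k\cap B_l=\emptyset$ for $l\ge k+2$. Also, the sets $D_k\setminus I_k$ are pairwise disjoint, since $D_k\setminus I_k$ is at distance at least $\delta_k/4>2\delta_{k+1}$ from $E_k$. Finally, the $I_k$ shrink to $0$. Thus, for every $t\in\T\setminus\{0\}$,
\begin{equation}\label{leave}
t\notin B_k\cup D_k\cup I_k\quad\text{for all large }k.
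\end{equation}

\medskip
{\bf Construction.} We use two systems of coordinates,
$$
x_2+ix_3=r_1e^{i\varphi_1},\qquad x_1+ix_3=r_2e^{i\varphi_2}.
$$
Lemma~\ref{lune} holds in both. The poles of each system lie on the great circle $x_3=0$, and their longitude in the other system is $0$ in $\T$. A real function on $S^2$ is called \emph{odd} if it is odd in each of $x_1,x_2,x_3$. Such a function is $\pi$-periodic in $\varphi_1$ and in $\varphi_2$.

At the beginning of step $k\ge3$ we have the numbers $\delta_3,\dots,\delta_{k+1}$ and odd functions $g_k^1,g_k^2\in C^\infty(S^2)$ such that
\begin{equation}\label{supp}
g_k^j(x)=0\quad\text{if }r_j>0,\ \varphi_j\notin D_k\qquad(j=1,2).
\end{equation}
To start, take any admissible $\delta_4$ satisfying \eqref{sep}, $g_3^2=0$, and $g_3^1=x_1x_2x_3\phi$. Here $\phi\ge0$ is smooth, even in each variable, supported in a small neighborhood of $(0,\pm1,0)$, and normalized so that the mean value of $x_1x_2x_3\,g_3^1$ is $1$.

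At step $k$, first choose $0<\rho\le1/k$ so small that
\begin{equation}\label{cap}
r_{3-j}\le2\rho\quad\text{implies}\quad r_j>0,\ \varphi_j\in\tfrac12I_{k+1}.
\end{equation}
Fix a smooth function $\psi$ equal to $1$ on $[0,\rho]$ and to $0$ on $[2\rho,\infty)$. Fix also an even $\beta\in C^\infty(\T)$ equal to $1$ near the arcs $\frac14J^\pm$, $J\in\cJ_k$, and to $0$ outside the arcs $\frac12J^\pm$. Both functions are real.

Let $0<\eps<2^{-k}$. By \eqref{supp}, $g_k^j$ is the sum of its parts over the arcs $J\in\cJ_k$. Apply Lemma~\ref{lune} to each part, with $s=k$, $\eta=\delta_{k+1}$ and accuracy $\eps/\#\cJ_k$. Let $h$ be the sum of the resulting functions, and put
$$
h_k^j(x)=\frac18\sum_{\epsilon_1,\epsilon_2,\epsilon_3=\pm1}\epsilon_1\epsilon_2\epsilon_3\,
\Re h(\epsilon_1x_1,\epsilon_2x_2,\epsilon_3x_3).
$$
This averaging fixes $g_k^j$ and commutes with $\Pi_n$. The changes of signs preserve $r_j$ and act on $\varphi_j\in\T$ by $\varphi_j\mapsto\pm\varphi_j$. Hence $h_k^j$ is odd and satisfies (i), and the estimates (ii), (iii) hold for $g_k^j,h_k^j$ wherever the respective condition on $x$ is fulfilled for all $J\in\cJ_k$.

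Split $u^j=g_k^j-h_k^j$ into three smooth odd functions:
\begin{gather*}
u^j_{\rm cap}=\psi(r_j)u^j,\qquad u^j_{\rm arc}=(1-\psi(r_j))\beta(\varphi_j)u^j,\\
v_k^j=(1-\psi(r_j))(1-\beta(\varphi_j))u^j .
\end{gather*}
The estimate (ii) holds on the support of $v_k^j$, and $\psi,\beta$ do not depend on $\eps$. We can therefore fix $\eps$ so that
\begin{equation}\label{small}
\sup_x|v_k^j|_k(x)\le2^{-k}.
\end{equation}
Define
\begin{equation}\label{next}
g_{k+1}^j=u^j_{\rm arc}+u^{3-j}_{\rm cap}.
\end{equation}
By \eqref{cap}, these functions satisfy \eqref{supp} with $k+1$ in place of $k$.

It remains to choose $\delta_{k+2}$. The function $\sum_nn^k|\Pi_nh_k^j(x)|$ is continuous, the sum being finite. By (iii), it is at most $\eps$ if $r_j\ge1/k$ and $\varphi_j$ either lies outside $A_k\cup A_{k+1}$ or is an endpoint of one of the arcs $J^\pm$, $J\in\cJ_k$. The remaining points of $E_{k+1}$ are interior to $I_k$. By uniform continuity, there is an admissible $\delta_{k+2}$, subject to \eqref{sep}, such that for $j=1,2$,
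\begin{equation}\label{block}
\sum_nn^k|\Pi_nh_k^j(x)|\le2^{-k}\quad\text{if }r_j\ge1/k,\ \varphi_j\notin B_k\cup I_k.
\end{equation}
This completes step $k$.

\medskip
{\bf Convergence.} Put $g_k=g_k^1+g_k^2$, and define $h_k$, $v_k$ in the same way. By \eqref{next},
\begin{equation}\label{tele}
g_k=h_k+v_k+g_{k+1}.
\end{equation}
By \eqref{small}, $f=g_3-\sum_kv_k$ belongs to $C^\infty(S^2)$. Hence $\|\Pi_nf\|_\infty=O(n^{-s})$ for all $s$, and $f=\sum_n\Pi_nf$. Set
$$
Y_n=\Pi_nf-\sum_{k\ge3}\Pi_nh_k;
$$
only the terms with $k<n$ contribute. By (i), $\|Y_n\|_\infty\le Ce^{\omega(n)}$. Since $\sum_k\|v_k\|_\infty\le1/2$, the function $f$ is not orthogonal to $x_1x_2x_3\in\cH_3$. Thus $Y_3=\Pi_3f\ne0$.

If $x_3=0$, then all $Y_n(x)$ vanish by oddness. If $x_3\ne0$, then $r_j>0$ and $\varphi_j\ne0$ in $\T$ for $j=1,2$. By \eqref{leave}, \eqref{supp} and \eqref{block}, for all large $k$ we have
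$$
g_k(x)=0,\qquad \sum_nn^k|\Pi_nh_k(x)|\le2^{1-k}.
$$
Hence $\sum_{k,n}n^s|\Pi_nh_k(x)|<\infty$ for every $s$. This gives (b), and allows us to change the order of summation. By \eqref{tele},
$$
\sum_nY_n(x)=g_3(x)-\sum_k\bigl(v_k(x)+h_k(x)\bigr)=\lim_{k\to\infty}g_k(x)=0.
$$
Dividing all $Y_n$ by $C$, we obtain Theorem~\ref{main}. \qed

\section{Quasianalytic decay}

\begin{proof}[Proof of Proposition~\rm\ref{decay}]
By the Baire category theorem, there is an open cap on which \eqref{null} holds and $|Y_n|\le Ce^{-\omega(n)}$ with one constant $C$. Apply the interior estimates, in balls of radius $1/n$, to the homogeneous harmonic extension of $Y_n$. They show that on a smaller cap $U$ the derivatives of $Y_n$ of order at most two are $O(n^2e^{-\omega(n)})$. Hence
$$
W(t,x)=\sum_nY_n(x)\cos\bigl((n+\tfrac12)t\bigr)
$$
is a $C^2$ solution of $W_{tt}=\Delta W-\frac14W$ in $\R\times U$, with $W=W_t=0$ for $t=0$. By the finite speed of propagation, for each $x\in U$ we have $W(t,x)=0$ for small $|t|$. Theorem~\ref{lev}, with the weight $\omega/4$, gives $Y_n(x)=0$ for all $n$ and all $x\in U$. (It is applied to $e^{-it/2}W(t,x)$, which has integer frequencies.) Since the $Y_n$ are real analytic, they vanish identically.
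\end{proof}

\section{A planar version of Theorem~\ref{main}}

For $f$ in the Schwartz space $\mathcal S(\R^d)$ we normalize $\hat f$ and define $\Pi_\lambda f$ by
$$
f(x)=\int_{\R^d}\hat f(\xi)e^{ix\cdot\xi}\,d\xi,\qquad
\Pi_\lambda f(x)=\int_{|\xi|=\lambda}\hat f(\xi)e^{ix\cdot\xi}\,dS(\xi).
$$
In this section $d=2$, $e(t)=(\cos t,\sin t)$, $x=re(\varphi)$, and
$$
|f|_s(x)=(1+r)^s\max_{|\gamma|\le s}|\partial^\gamma f(x)|.
$$

\begin{lemma}\label{sector}
Let $J,\eta,\rho,\eps,s$ be as in Lemma~\ref{lune}. Let $g$ be smooth for $r>0$, rapidly decreasing at infinity with all derivatives, $\pi$-periodic in $\varphi$, and equal to zero for $\varphi\notin\frac12J$. There is $h$ with $\hat h\in C_c^\infty(\{|\xi|>s\})$ such that

{\rm (i)} $|\hat h(\xi)|\le\eps e^{\omega(|\xi|)}$;

{\rm (ii)} $|g-h|_s(x)\le\eps$ if $r\ge\rho$ and $\varphi\notin\frac14J^-\cup\frac14J^+$;

{\rm (iii)} $\int_0^\infty\lambda^s|\Pi_\lambda h(x)|\,d\lambda\le\eps$ if $r\ge\rho$ and $\varphi$ is not an interior point of any of the three arcs $J^-$, $J$, $J^+$.
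\end{lemma}

\begin{proof}
Let $J=[0,\pi/q]$, and define $\tilde g$ and $\chi$ as before. Define $\kappa\in(0,1/2)$ and $\sigma$ by
$$
(1-2\kappa)^2=1-\frac{\rho^2}{1+\rho^2}\sin^2(\eta/8),\qquad\sigma(t)=\min(\omega(t),\kappa t),
$$
and set
$$
N(f)=\sup_{r\ge\rho}|f|_s(x),\qquad
N^*(f)=\max_{|\gamma|\le2s}\sup_\xi|\partial^\gamma\hat f(\xi)|e^{-\sigma(|\xi|)}.
$$

We claim that, for every $\eps'>0$, the set $V$ of functions $f$ with $\hat f\in C_c^\infty(\{|\xi|>s\})$ and $N^*(f)<\eps'$ is dense in $\mathcal S(\R^2)$ for the seminorm $N$. Let $\mu$ be an $N$-continuous functional bounded on $V$. It is a tempered distribution vanishing for $r<\rho$. If $\hat\phi\in C_c^\infty(\{|\xi|<1\})$, then the continuous function $\nu(\xi)=\mu(\phi(x)e^{ix\cdot\xi})$ is $O(e^{-\sigma(|\xi|-1)})$ at infinity. Thus $\phi\mu=\hat\nu$ is a continuous function vanishing near $0$. Its restriction to a line through $0$ is the Fourier transform of the projection of $\nu(\xi)\,d\xi$ to this line, and this projection has tails $O(e^{-\sigma(t-1)/2})$. By Theorem~\ref{lev}, $\phi\mu=0$. The functions $\phi$ have no common zero, so $\mu=0$. The claim follows from the Hahn--Banach theorem.

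The Fourier series $\sum_{m\in q\mathbb N}u_m(r)\sin m\varphi$ of $\tilde g$ converges with respect to $N$, since $N(\partial_\varphi^l\tilde g)<\infty$ for all $l$. Fix a partial sum with error at most $\eps/4$. Each of its terms agrees with a Schwartz function for $r\ge\rho$. Approximate it by an element of $V$, and project this element to the functions of the form $u(r)\sin m\varphi$. The projection is an average over $O(2)$ with a bounded density. Hence it commutes with the Fourier transform and is bounded for $N$ and $N^*$. We obtain $\tilde h$ with $N(\tilde g-\tilde h)\le\eps/2$, whose Fourier transform at $\lambda e(\theta)$ is $\sum_ma_m(\lambda)\sin m\theta$, where
$$
a_m\in C_c^\infty(s,\infty),\qquad|a_m^{(l)}(\lambda)|\le C\eps'e^{\sigma(\lambda)},\quad l\le2s.
$$
Neither the finite set of indices $m\in q\mathbb N$ nor the constants $C$ depend on $\eps'$. All $\Pi_\lambda\tilde h$ vanish when $\varphi$ is an endpoint of $J$.

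The modified Bessel functions $\Lambda_m(\lambda)=\int_0^{2\pi}e^{\lambda\cos t}\cos mt\,dt$ are positive and, for fixed $m$, comparable to $\lambda^{-1/2}e^\lambda$ on $[1,\infty)$. All their derivatives are bounded by $\Lambda_0$. Put
$$
b(\lambda,t)=\sum_m\frac{a_m(\lambda)}{\Lambda_m(\lambda)}\sin mt,\qquad
\hat h(\xi)=\int_0^{2\pi}e^{\xi\cdot e(t)}\,b(|\xi|,t)\chi(t)\,dt .
$$
Then $|\hat h(\xi)|\le C\eps'e^{\sigma(|\xi|)}$ and
\begin{equation}\label{best}
|\partial_\lambda^lb(\lambda,t)|\le C\eps'\lambda^{1/2}e^{(\kappa-1)\lambda},\qquad l\le2s.
\end{equation}
If $\chi$ is replaced by $1$, then $h$ becomes $\tilde h$. Therefore
\begin{equation}\label{diff}
\Pi_\lambda h(x)-\chi(\varphi)\Pi_\lambda\tilde h(x)
=\lambda\int_0^{2\pi}K\,b(\lambda,t)\bigl(\chi(t)-\chi(\varphi)\bigr)\,dt,
\end{equation}
where
\begin{gather*}
K=\int_0^{2\pi}e^{i\lambda(x-ie(t))\cdot e(\theta)}\,d\theta=\int_0^{2\pi}e^{i\lambda w\cos\theta}\,d\theta,\\
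w^2=(x-ie(t))\cdot(x-ie(t))=r^2-1-2ir\cos(t-\varphi).
\end{gather*}
The two expressions for $K$ agree when $x-ie(t)$ is replaced by a real vector, and hence always, by analytic continuation. The formula for $w^2$ gives
$$
\bigl(1+(\Re w)^2\bigr)\bigl(1-(\Im w)^2\bigr)=r^2\sin^2(t-\varphi).
$$
Thus $|\Im w|\le1$ and $(\Re w)^2=r^2-1+(\Im w)^2\le r^2$. If $x$ is as in (ii) and $\chi(t)\ne\chi(\varphi)$, it follows that $|\Im w|\le1-2\kappa$. Integration by parts shows that the $l$-th derivative of $K$ with respect to $w^2$ is a constant multiple of $\lambda^{2l}\int_0^{2\pi}e^{i\lambda w\cos\theta}\sin^{2l}\theta\,d\theta$. Hence, for these $x,t$ and for $\lambda\ge1$,
\begin{equation}\label{kest}
|\partial_x^\gamma K|\le C\lambda^{2|\gamma|}(1+r)^{|\gamma|}e^{(1-2\kappa)\lambda},\qquad|\gamma|\le s.
\end{equation}
By \eqref{best} and \eqref{kest}, the expression \eqref{diff} is bounded by $C\eps'\lambda^{3/2}e^{-\kappa\lambda}$. For small $\eps'$ we get (i) and (iii), as in Lemma~\ref{lune}.

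To get (ii), we use the operator $L=1-\partial_\lambda^2-\lambda^{-1}\partial_\lambda$, which is symmetric with respect to $\lambda\,d\lambda$. By Bessel's equation, $LK=(1+w^2)K$, so that
$$
\int_0^\infty Kb\,\lambda\,d\lambda=(1+w^2)^{-s}\int_0^\infty K\,(L^sb)\,\lambda\,d\lambda .
$$
Since $|1+w^2|\ge r^2$, the function $(1+w^2)^{-s}$ and its derivatives in $x$ are $O((1+r)^{-2s})$ for $r\ge\rho$. Integrating \eqref{diff} in $\lambda$ and using \eqref{best}, \eqref{kest}, we obtain $|h-\chi(\varphi)\tilde h|_s(x)\le C\eps'$. Together with \eqref{chig}, this gives (ii).
\end{proof}

\begin{proof}[Proof of Theorem~\rm\ref{plane}]
We follow the construction of Section~\ref{sphere}. A non-zero Schwartz function cannot be symmetric about two different points, so the rule \eqref{next} has to be changed.

Let $p=(1,0)$, and let $(r_1,\varphi_1)$, $(r_2,\varphi_2)$ be the polar coordinates with poles $0$ and $p$. Now $g_k^j$ is a real Schwartz function satisfying \eqref{supp}, odd in $x_2$, and invariant under the half-turn about the $j$-th pole. We start with $g_3^2=0$ and a non-zero $g_3^1$ supported near $\pm p$. Its Fourier transform is entire, so we may assume that $\max_{|\xi|\le3}|\hat g_3^1(\xi)|=1$.

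At step $k$, choose $\rho\le1/k$ so that the discs of radius $2\rho$ about $\pm p,\pm2p$ lie in $\{r_1>0,\ \varphi_1\in\frac12I_{k+1}\}$. Then the discs of this radius about $0$ and $2p$ lie in $\{r_2>0,\ \varphi_2\in\frac12I_{k+1}\}$. We obtain $h_k^j$ from Lemma~\ref{sector}, applied at the $j$-th pole, by summing over $\cJ_k$, taking the real part, and averaging over the four symmetries of $g_k^j$. These symmetries again act by $\varphi_j\mapsto\pm\varphi_j$. Define $u^j_{\rm cap}$, $u^j_{\rm arc}$, $v_k^j$ as before, and arrange \eqref{small}, with $|\cdot|_k$ centered at the $j$-th pole. Writing $a=u^1_{\rm cap}$ and $c=u^2_{\rm cap}$, put
\begin{align*}
g_{k+1}^1(x)&=u^1_{\rm arc}(x)+c(x)+c(-x)-\tfrac12\bigl(a(x-2p)+a(x+2p)\bigr),\\
g_{k+1}^2(x)&=u^2_{\rm arc}(x)+\tfrac12\bigl(a(x)+a(x-2p)\bigr).
\end{align*}
These functions satisfy \eqref{supp}, and they have the required symmetries because $a(-x)=a(x)$. By uniform continuity on compact sets, we can choose $\delta_{k+2}$ so that, in place of \eqref{block},
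\begin{equation}\label{block2}
\int_0^\infty\lambda^k|\Pi_\lambda h_k^j(x)|\,d\lambda\le2^{-k}
\quad\text{if }\tfrac1k\le r_j\le k,\ \varphi_j\notin B_k\cup I_k.
\end{equation}

Set $g_k(x)=g_k^1(x)+g_k^2(x)+g_k^2(-x)$, and define $h_k$, $v_k$ in the same way. The translates of $a$ cancel in $g_{k+1}$, and \eqref{tele} holds. By \eqref{small}, $f=g_3-\sum_kv_k$ is a Schwartz function, and $\sum_k\|\hat v_k\|_\infty<1$. Put
$$
F=\hat f-\sum_{k\ge3}\hat h_k .
$$
The sum is locally finite, so $F\in C^\infty(\R^2)$. Moreover, $|F(\xi)|\le Ce^{\omega(|\xi|)}$, and $F=\hat f\not\equiv0$ for $|\xi|\le3$.

If $x_2=0$, then the integrals of $F(\xi)e^{ix\cdot\xi}$ over the circles $|\xi|=\lambda$ vanish, since $F$ is odd in $\xi_2$. If $x_2\ne0$, apply \eqref{leave} to $\varphi_1(x)$ and $\varphi_2(\pm x)$. By \eqref{supp} and \eqref{block2}, $g_k(x)=0$ for large $k$, and
$$
\sum_k\int_0^\infty\lambda^s|\Pi_\lambda h_k(x)|\,d\lambda<\infty,\qquad s\ge0.
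$$
This proves the last assertion of the theorem and shows that the limit in \eqref{nullint} equals $f(x)-\sum_kh_k(x)=\lim_kg_k(x)=0$. It remains to divide $F$ by $C$.
\end{proof}

\section{An application to higher dimensions}

\begin{proof}[Proof of Theorem~\rm\ref{high}]
Let $M$ be $S^d$ or $\R^d$, $d\ge3$. We write its points as $x=(y,z)$ with $y\in\R^3$, and let $SO(3)$ act on $y$. For $M=S^d$, let $\Pi_\lambda$ be the projection onto $\cH_\lambda(S^d)$, and let $d\lambda$ be the counting measure on the non-negative integers. In both cases $\Pi_\lambda$ commutes with $SO(3)$. For smooth $f$ supported in a fixed compact set we have $f=\int\Pi_\lambda f\,d\lambda$, and for each $s$ there is $l$ such that
\begin{equation}\label{smooth}
\|\Pi_\lambda f\|_\infty\le C(1+\lambda)^{-s-2}\|f\|_{C^l}.
\end{equation}

Fix a real, non-zero, $SO(3)$-invariant $\psi\in C^\infty(M)$ vanishing near $\{y=0\}$. For $M=\R^d$, let it be supported in $\{|x|\le e^{-3}\}$. Put
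$$
TY(x)=\psi(x)Y(y/|y|),\qquad Y\in\cH_n .
$$
Fix $x\in M$, and choose $\theta\in S^2$ with $y=|y|\theta$. The functional $Y\mapsto\Pi_\lambda TY(x)$ on $\cH_n$ is invariant under the rotations fixing $\theta$. By the uniqueness of zonal harmonics, it is a multiple of evaluation at $\theta$:
$$
\Pi_\lambda TY(x)=\alpha_n(\lambda)Y(\theta),\qquad\alpha_n(\lambda)=\Pi_\lambda TZ_n(x),
$$
where $Z_n(\theta')=P_n(\theta\cdot\theta')$. Since $\|Z_n\|_\infty=Z_n(\theta)=1$, Bernstein's inequality and \eqref{smooth} give
\begin{equation}\label{alpha}
|\alpha_n(\lambda)|\le C(1+\lambda)^{-s-2}(1+n)^l,\qquad\int\alpha_n(\lambda)\,d\lambda=\psi(x),
\end{equation}
with $C$ independent of $x$.

Take $Y_n$ from Theorem~\ref{main} for the weight $\min(\omega(t)/2,t)$, and set $U_\lambda=\sum_n\Pi_\lambda TY_n$. By \eqref{alpha} and the properties (b), (c),
\begin{gather*}
\int(1+\lambda)^s|U_\lambda(x)|\,d\lambda\le C\sum_n(1+n)^l|Y_n(\theta)|<\infty,\\
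\int U_\lambda(x)\,d\lambda=\psi(x)\sum_nY_n(\theta)=0.
\end{gather*}

Next we estimate the growth. Integrating first over the orbits of $SO(3)$, we see that $TY_n$ is orthogonal to the polynomials in $x$ of degree less than $n$. For $M=S^d$, only the terms with $n\le\lambda$ therefore contribute to $U_\lambda$. Thus $U_\lambda\in\cH_\lambda(S^d)$ and, by \eqref{alpha},
$$
\|U_\lambda\|_\infty\le C(1+\lambda)^{l+1}e^{\omega(\lambda)/2}\le C'e^{\omega(\lambda)}.
$$
For $M=\R^d$, the same orthogonality and Taylor's formula give
$$
|\widehat{TY_n}(\xi)|\le C\|Y_n\|_\infty\min\Bigl(1,\frac{(e^{-3}|\xi|)^n}{n!}\Bigr),
$$
which is at most $Ce^{-n}$ for $n\ge|\xi|$. Hence $F=\sum_n\widehat{TY_n}$ converges locally uniformly, and
$$
|F(\xi)|\le C(1+|\xi|)e^{\omega(|\xi|)/2}\le C'e^{\omega(|\xi|)}.
$$
The differentiated series also converge locally uniformly, because $x^\gamma TY_n$ is orthogonal to the polynomials of degree less than $n-|\gamma|$. Thus $F\in C^\infty(\R^d)$ and $U_\lambda(x)=\int_{|\xi|=\lambda}F(\xi)e^{ix\cdot\xi}\,dS(\xi)$.

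Finally, the terms with different $n$ belong to inequivalent representations of $SO(3)$. If all $U_\lambda$ vanished, then all $TY_n$, and hence all $Y_n$, would vanish. Dividing by $C'$ completes the proof.
\end{proof}

\begin{remark}
We do not know whether the divergence of the integral in \eqref{weight} is necessary in Theorems~\ref{main} and~\ref{plane}. In particular, our results do not decide whether uniqueness holds for series and integrals of polynomial growth.
\end{remark}

\end{document}
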